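\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Type II singularities on manifolds of general type]{Type II singularities of K\"ahler-Ricci flow on manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega(t)$ be a K\"ahler-Ricci flow on a compact manifold with a finite singular time, and $F$ a fibre of the contraction defined by its limit class. We prove that if the singularity is of type I, then every blow-up limit along $F$ has the homotopy type of $F$. Consequently, the singularity is of type II whenever $F$ has an odd Betti number in some odd degree. As an application, we find in each dimension $n\ge 4$ a projective manifold of general type on which the flow from every K\"ahler metric develops a finite time singularity of type II. These appear to be the first finite time type II singularities of K\"ahler-Ricci flow at which the volume does not collapse. We also obtain type II singularities at flipping contractions and on threefolds fibred in cubic surfaces.
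\end{abstract}

\maketitle

\section{Introduction}

On a compact K\"ahler manifold $(X,\omega_0)$ of dimension $n$, Hamilton's Ricci flow takes the form
\begin{align}\label{flow}
\frac{\partial\omega(t)}{\partial t}=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0 .
\end{align}
By \cite{TZ}, the solution exists up to the first time $T$ at which the class $[\omega_0]-2\pi t\,c_1(X)$ is no longer K\"ahler. In the program of Song and Tian \cite{ST2}, a singularity at a time $T<\infty$ carries out a step of the minimal model program. Accordingly, we assume that $T<\infty$ and that there is a holomorphic map $\Phi$ from $X$ into a compact K\"ahler manifold $(Y,\omega_Y)$ with
\begin{align}\label{class}
[\omega_0]-2\pi T c_1(X)=[\Phi^*\omega_Y].
\end{align}
By the base point free theorem, such a map exists whenever $[\omega_0]/2\pi$ is rational. A \emph{fibre} will mean a connected component of a non-empty set $\Phi^{-1}(y)$. The singularity is \emph{non-collapsing} if the volume of $\omega(t)$ has a positive limit, as at divisorial and flipping contractions. It is of \emph{type I} if
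\begin{align}\label{typeI}
\sup_{X\times[0,T)}(T-t)|\Rm|<\infty,
\end{align}
and of \emph{type II} otherwise.

Li, Tian and Zhu \cite{LTZ} discovered that type II singularities of (\ref{flow}) exist. Their examples are Fano compactifications of semisimple groups, and Miao and Tian \cite{MT} later found examples among Fano threefolds. In these examples the whole manifold shrinks to a point. For non-collapsing singularities the known results point the other way. On surfaces they are always of type I by a theorem of Conlon, Hallgren and Ma \cite{CHM}, which has recently been extended to the collapsing case \cite{CCHZ, XZ2}. In higher dimensions, (\ref{typeI}) holds for the contractions with Calabi symmetry studied in \cite{So, JST}. In general, Jian and Song \cite{JS1, JS2} have proved type I bounds for the scalar curvature and for the diameter of the fibres. Local type II singularities do occur for Riemannian metrics \cite{GZ}, but those solutions are not K\"ahler.

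This leaves the following problem. \emph{Is every non-collapsing finite time singularity of the K\"ahler-Ricci flow of type I?} In other words, can a birational step of the minimal model program produce a type II singularity? We answer this by means of a topological criterion, which requires no symmetry of the manifold or of the metric.

\begin{theo}\label{criterion}
Let $\omega(t)$ be a solution of (\ref{flow}) satisfying (\ref{class}). Suppose that $\Phi$ has a fibre $F$ whose Betti number $b_k(F)$ is odd for some odd $k$. Then $\omega(t)$ is of type II.
\end{theo}

A smooth fibre never satisfies this condition, but a very mildly singular one can. For instance, a cubic threefold with one node has $b_3=9$. Using such fibres, we prove

\begin{theo}\label{general-type}
For every $n\ge4$ there is a projective manifold $X$ of general type and dimension $n$ on which the flow (\ref{flow}), starting from any K\"ahler metric in any K\"ahler class, develops a non-collapsing finite time singularity of type II. Moreover, $X$ can be chosen with any one of the following properties:
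\begin{itemize}
\item[(a)] the limit class contracts a divisor, for any $n\ge4$;
\item[(b)] the limit class defines a flipping contraction, for any $n\ge7$;
\item[(c)] the same conclusion holds on every sufficiently small deformation of $X$, for $n=5$.
\end{itemize}
\end{theo}

The simplest example is obtained from a hypersurface of degree $7$ in $\PP^5$ by blowing up a triple point whose projectivized tangent cone has one node. Part (c) shows that a non-collapsing type II singularity may survive every small perturbation of the metric, the K\"ahler class and the complex structure.

The method also applies to Mori fibre spaces over a curve. By \cite{CCHZ, XZ2}, the dimension in the next theorem is the lowest possible.

\begin{theo}\label{threefold}
Let $X\subset\PP^3\times\PP^1$ be a general hypersurface of bidegree $(3,2)$. Then every solution of (\ref{flow}) on $X$ satisfies (\ref{class}) with $\Phi$ the projection to $\PP^1$, and is of type II.
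\end{theo}

Our strategy is taken from \cite{LTZ}. There, a type I bound produces a smooth soliton in the limit, a rigidity theorem identifies the limit with the original manifold, and that manifold is known to carry no soliton. The rigidity comes from the group action. Here there is no group, and the limit is non-compact and sees only a shrinking neighborhood of one fibre. We replace the rigidity of the complex structure by that of the homotopy type: under (\ref{typeI}), every limit along $F$ is homotopy equivalent to $F$ (cf. Theorem \ref{homotopy}). The obstruction then comes from the torus action which the soliton itself generates, through an argument of Frankel \cite{Fr}.

The proof of Theorem \ref{homotopy} has two steps. In Proposition \ref{limit}, we obtain the soliton potentials of all the limits from a single function on $X\times[0,T)$. This is a form of the known blow-up theory of type I flows \cite{Na, EMT, CZ, MM}. In Proposition \ref{nested}, we show that sublevel sets of this function decrease to $F$ without changing their topology. Type I limits have previously been identified from the contracted set on surfaces \cite{CCD} and studied for the blow-down to a smooth point \cite{XZ1}. Morse theory of the soliton potential is also used in \cite{CDS, SZ}.

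The paper is organized as follows. Section 2 recalls two known facts. Propositions \ref{limit} and \ref{nested} are proved in Sections 3 and 4, and Theorem \ref{criterion} in Section 5. In Section 6, we construct the examples and prove Theorems \ref{general-type} and \ref{threefold}.

\section{Preliminaries on the flow and its solitons}

Throughout, $c$ and $C$ denote positive constants independent of $t$.

\subsection{A lower bound for the metric}
The following estimate is standard (cf. \cite{ST1, Zh}).

\begin{lem}\label{schwarz}
Under (\ref{class}), we have $\omega(t)\ge c\,\Phi^*\omega_Y$ on $X\times[0,T)$.
\end{lem}

\begin{proof}
Put $\theta=\Phi^*\omega_Y$ and $\chi=(\theta-\omega_0)/T$, and choose a volume form $\Omega$ with $\sqrt{-1}\partial\bar\partial\log\Omega=\chi$. Then
$$\omega(t)=\omega_0+t\chi+\sqrt{-1}\partial\bar\partial\varphi,\qquad \dot\varphi=\log\frac{\omega(t)^n}{\Omega},\qquad \varphi(0)=0.$$
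The scalar curvature is bounded below, so $\ddot\varphi$, $\dot\varphi$ and $\varphi$ are bounded above. Hence so is $v=(T-t)\dot\varphi+\varphi+nt$. With $\Delta_\omega=\tr_\omega\sqrt{-1}\partial\bar\partial$, we have
$$(\partial_t-\Delta_\omega)v=(T-t)\tr_\omega\chi+\tr_\omega(\omega_0+t\chi)=\tr_\omega\theta .$$
The parabolic Schwarz lemma \cite{ST1} gives $(\partial_t-\Delta_\omega)\log\tr_\omega\theta\le C\tr_\omega\theta$ wherever $\tr_\omega\theta>0$. The maximum principle for $\log\tr_\omega\theta-Cv$ now bounds $\tr_\omega\theta$ from above.
\end{proof}

\subsection{Betti numbers of shrinking solitons}
A \emph{shrinking soliton} will mean a complete connected K\"ahler manifold $(N,g,J)$ with a function $f$ such that
\begin{align}\label{soliton}
\Ric+\nabla^2f=\tfrac12 g .
\end{align}
The next lemma is Frankel's theorem \cite{Fr}, applied to a sublevel set of $f$.

\begin{lem}\label{frankel}
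Suppose that $f$ is proper and bounded below, with compact critical set. Then the critical set is a finite disjoint union of compact complex submanifolds $Z_j$, and there are integers $l_j\ge0$ such that
\begin{align}\label{perfect}
b_k(N)=\sum_j b_{k-2l_j}(Z_j)\quad\text{for all }k.
\end{align}
In particular, $b_k(N)$ is even for every odd $k$.
\end{lem}

\begin{proof}
By (\ref{soliton}), $\nabla^2f$ is $J$-invariant, so $\xi=J\nabla f$ is a Killing field. Its zero set is a disjoint union of totally geodesic submanifolds $Z_j$, with tangent spaces $\ker\nabla\xi=\ker\nabla^2f$. Thus $f$ is a Morse-Bott function, each $Z_j$ is complex, and the negative normal bundle of $Z_j$ is a complex bundle, of rank $l_j$ say.

Let $U=\{f\le A\}$, where $A$ exceeds all critical values. Then $U$ is a compact deformation retract of $N$. The Morse-Bott inequalities give ``$\le$'' in (\ref{perfect}) for each $k$. The flow of $\xi$ preserves $f$ and fixes a point, so its closure in the isometry group is a compact torus. This torus acts on $U$ with fixed set $\bigcup_jZ_j$. For a torus action on a compact manifold with boundary, the total Betti number of the fixed set is at most that of the manifold \cite[Chapter III]{Br}. Hence equality holds for every $k$. The last assertion follows from the Hodge decomposition on the compact K\"ahler manifolds $Z_j$.
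\end{proof}

\section{Deformation of potential functions}

In this section and the next, we assume (\ref{class}) and (\ref{typeI}), and we fix a fibre $F$ and a point $p\in F$. Put
$$g(t)=2\,\omega(t)(\cdot,J\cdot),\qquad \tau=T-t,\qquad \hat g(t)=\tau^{-1}g(t).$$
Then $\partial_tg=-2\Ric(g)$. We write $R$ and $\Delta$ for the Riemannian scalar curvature and Laplacian. By (\ref{typeI}), Shi's estimates and Perelman's non-collapsing theorem \cite[Section 4]{Pe}, the curvature of $\hat g(t)$ and all its derivatives are uniformly bounded, and the injectivity radius is uniformly bounded below.

We need the constant in the following proposition to be the same for all limits, so we include the proof.

\begin{prop}\label{limit}
There are a function $f\in C^\infty(X\times[0,T))$ and a constant $C_0$ with the following property. Every sequence $t_i\to T$ has a subsequence along which $(X,\hat g(t_i),J,f(\cdot,t_i),p)$ converges in the smooth Cheeger-Gromov topology to a shrinking soliton $(N,g_\infty,J_\infty,f_\infty,p_\infty)$, and
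\begin{itemize}
\item[(a)] $(T-t_i)\,\partial_tf(\cdot,t_i)\to|\nabla f_\infty|^2$ locally uniformly;
\item[(b)] $\big||\nabla f_\infty|^2-f_\infty\big|\le C_0$;
\item[(c)] $\frac18d^2-C_0\le f_\infty\le d^2+C_0$, where $d$ is the distance from $p_\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $s_j\uparrow T$, and let $u_j$ be the fundamental solution of the conjugate heat equation $\partial_tu=-\Delta u+Ru$ based at $(p,s_j)$. Each $u_j(\cdot,t)$ is positive with integral $1$. By parabolic estimates, a subsequence converges smoothly on compact subsets of $X\times[0,T)$ to a solution $u$ with integral $1$. It is positive by the strong maximum principle. Define $f_j$ and $f$ by
$$u_j=(4\pi(s_j-t))^{-n}e^{-f_j},\qquad u=(4\pi\tau)^{-n}e^{-f}.$$

By \cite[Corollaries 9.3 and 9.5]{Pe},
$$(s_j-t)(2\Delta f_j-|\nabla f_j|^2+R)+f_j-2n\le0,$$
and $f_j$ is at most the reduced distance from $(p,s_j)$. We estimate the latter by the constant path. Since $R(p,s_j-\sigma)\le C/\sigma$,
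$$f_j(p,t)\le\frac1{2\sqrt{s_j-t}}\int_0^{s_j-t}\sqrt\sigma\,R(p,s_j-\sigma)\,d\sigma\le C.$$
Letting $j\to\infty$, we get
\begin{align}\label{base}
f(p,t)\le C
\end{align}
and
$$\mathcal W(t)=\int_X\big[\tau(2\Delta f-|\nabla f|^2+R)+f-2n\big]u\,dV\le0 .$$
Perelman's monotonicity formula \cite[Section 3]{Pe} therefore gives
\begin{align}\label{finite}
\int_0^T\!\!\int_X2\tau\Big|\Ric+\nabla^2f-\frac g{2\tau}\Big|^2u\,dV\,dt\le-\mathcal W(0)<\infty .
\end{align}

Now let $\tau_i=T-t_i$, and consider
$$g^i(s)=\tau_i^{-1}g(T+\tau_is),\qquad u^i(s)=\tau_i^n\,u(T+\tau_is),\qquad s\in[-2,-\tfrac14].$$
These flows have uniformly bounded geometry, and $u^i$ is a positive solution of the conjugate heat equation with integral $1$. Interior estimates bound $u^i$ and all its derivatives on $X\times[-2,-\frac12]$. By (\ref{base}), $u^i(p,s)\ge c$. None of these bounds depends on the sequence $t_i$.

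By Hamilton's compactness theorem \cite{Ha}, a subsequence converges smoothly to a complete K\"ahler-Ricci flow on a manifold $N$, together with a solution $u_\infty\ge0$ of the conjugate heat equation. Since $u_\infty(p_\infty,s)\ge c$, it is positive for $s<-\frac12$, and we write $u_\infty=(4\pi|s|)^{-n}e^{-f_\infty}$. The integral in (\ref{finite}) is invariant under parabolic rescaling, and its part over $[T-2\tau_i,T)$ tends to zero. Hence
$$\Ric+\nabla^2f_\infty=\frac{g_\infty}{2|s|}\quad\text{for }s\in(-2,-\tfrac12).$$
The trace of this identity and the conjugate heat equation give
$$\partial_sf_\infty=-\Delta f_\infty+|\nabla f_\infty|^2-R+\frac n{|s|}=|\nabla f_\infty|^2 .$$
At $s=-1$ we obtain (\ref{soliton}) and (a).

By (\ref{soliton}) and the Bianchi identity, $R+|\nabla f_\infty|^2-f_\infty$ is constant on $N$. The bounds on $u^i$ control $f_\infty$ and $\nabla f_\infty$ at $p_\infty$, and $|R|\le C$. This proves (b). By (b), $\sqrt{f_\infty+C}$ is $\frac12$-Lipschitz for $C$ large, which gives the upper bound in (c).

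Finally, let $\gamma:[0,r]\to N$ be a minimizing unit speed geodesic from $p_\infty$. The curvature is bounded, so the second variation formula gives $\int_0^r\Ric(\gamma',\gamma')\le C$ with $C$ independent of $r$ (cf. \cite[Lemma 8.3]{Pe}). By (\ref{soliton}), $(f_\infty\circ\gamma)'(r)\ge r/2-C$. Integrating, we get the lower bound in (c).
\end{proof}

The whole fibre stays at bounded distance from the base point. A bound of this kind is proved in \cite{JS2} without (\ref{typeI}); in our case it is elementary.

\begin{lem}\label{diameter}
There is $\Lambda$ such that $d_{\hat g(t)}(p,x)\le\Lambda$ for all $x\in F$ and $t\in[0,T)$.
\end{lem}

\begin{proof}
Let $Z$ be an irreducible component of $F$ of positive dimension. By (\ref{class}),
$$[\omega(t)]=\frac\tau T[\omega_0]+\frac tT[\Phi^*\omega_Y],$$
and $\Phi$ is constant on $Z$. So the volume of $Z$ with respect to $\hat g(t)$ is independent of $t$. An analytic subset of a K\"ahler manifold is stationary and has density at least $1$ at each of its points. Since $\hat g(t)$ has uniformly bounded geometry, the monotonicity formula shows that each unit ball centred on $Z$ meets $Z$ in volume at least $c$. Thus $Z$ is covered by a bounded number of balls of radius $2$. The same then holds for $F$, and $F$ is connected.
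\end{proof}

\section{Deformation of neighborhoods of a fibre}

In this section, we use the function $f$ to compare the limits with neighborhoods of $F$ in the fixed manifold $X$.

\begin{prop}\label{nested}
There are $t_0<T$ and compact domains $U_t\subset X$ with smooth (possibly empty) boundary, $t\in[t_0,T)$, such that:
\begin{itemize}
\item[(a)] for $t<t'$ we have $U_{t'}\subset U_t$, and this inclusion is a homotopy equivalence;
\item[(b)] every limit $N$ in Proposition \ref{limit} is diffeomorphic to the interior of $U_t$;
\item[(c)] each $U_t$ is a neighborhood of $F$, and $\bigcap_tU_t=F$.
\end{itemize}
\end{prop}

\begin{proof}
Let $B_t(r)$ be the open ball of radius $r$ about $p$ for $\hat g(t)$. Put $A=\Lambda^2+C_0+2$, and choose $\rho>\Lambda$ with $\rho^2/8-C_0\ge A+2$.

\textbf{Claim:} For all $t$ close to $T$, the function $f=f(\cdot,t)$ satisfies
\begin{align}
&f<A&&\text{on }F,\label{c1}\\
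&f>A&&\text{on }B_t(2\rho)\setminus B_t(\rho),\label{c2}\\
&|\nabla f|^2_{\hat g(t)}>1,\quad \tau\,\partial_tf>1&&\text{on }B_t(2\rho)\cap\{f=A\}.\label{c3}
\end{align}

Otherwise, one of these fails at points $x_i\in B_{t_i}(2\rho)$ with $t_i\to T$. We pass to a limit as in Proposition \ref{limit}, with $x_i\to x_\infty\in N$. In the first case $d(x_\infty)\le\Lambda$ by Lemma \ref{diameter}, while $f_\infty(x_\infty)\ge A$. In the second case $d(x_\infty)\ge\rho$, while $f_\infty(x_\infty)\le A$. Both contradict part (c) of that proposition. In the third case $f_\infty(x_\infty)=A$, so $|\nabla f_\infty|^2(x_\infty)\ge2$ by its part (b). Both quantities in (\ref{c3}) converge to this number, which is again a contradiction. The Claim is proved.

Choose $t_0$ such that the Claim holds on $[t_0,T)$, and define
$$U_t=\{x\in B_t(2\rho)\mid f(x,t)\le A\}.$$
By (\ref{c2}) and (\ref{c3}), this is a compact domain in $B_t(\rho)$ with smooth boundary. By (\ref{c1}), it is a neighborhood of $F$. Since $d_{\hat g(t)}(p,x)$ is continuous in $(x,t)$, the set $\mathcal U=\{(x,t)\mid x\in U_t\}$ is closed in $X\times[t_0,T)$, and near each of its points it is defined by the single inequality $f\le A$.

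We first show that the domains decrease. Suppose that $x\in U_{t'}\setminus U_t$ with $t<t'$, and let $s\in(t,t']$ be the first time after $t$ at which $x\in U_s$. Either $f(x,s)<A$, or $f(x,s)=A$ and $\partial_tf(x,s)>0$ by (\ref{c3}). In both cases $x\in U_{s'}$ for $s'$ slightly smaller than $s$, a contradiction.

Next choose a smooth time-dependent vector field $V$ on $X$ which equals $-(\partial_tf)\nabla f/|\nabla f|^2$ near the closed hypersurface $\Sigma=\mathcal U\cap\{f=A\}$. Then $\partial_t+V$ is tangent to $\Sigma$, so its flow gives diffeomorphisms $h_{t,s}:U_t\to U_s$. For $s\in[t,t']$, the maps $h_{t,s}:U_t\to U_s\subset U_t$ form a homotopy from the identity of $U_t$ to the composition of $h_{t,t'}$ with the inclusion $U_{t'}\subset U_t$. This proves (a).

Let $N$ be a limit along $t_i\to T$, and put $U_\infty=\{f_\infty\le A\}$. By Proposition \ref{limit}, $f_\infty$ is proper and has no critical points in $\{f_\infty\ge A-1\}$. Hence $N$ is diffeomorphic to the interior of $U_\infty$. Let $\Psi_i$ be the embeddings of the ball $B(p_\infty,3\rho)$ into $X$ which realize the convergence. The functions $f(\cdot,t_i)\circ\Psi_i$ converge smoothly to $f_\infty$, and $A$ is a regular value of $f_\infty$. So for large $i$, a small isotopy changes $\Psi_i$ into a diffeomorphism
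\begin{align}\label{diffeo}
\Psi_i':U_\infty\longrightarrow U_{t_i}.
\end{align}
This proves (b). We note for later use that $\Psi_i'$ preserves the orientation and the first Chern class, because $\Psi_i^*J\to J_\infty$.

By (b), each $U_t$ is connected. Hence $F'=\bigcap_tU_t$ is a compact connected set containing $F$. Every point of $U_t$ has $g(t)$-distance at most $\rho\sqrt\tau$ from $p$. By Lemma \ref{schwarz}, $\Phi(U_t)$ lies in the ball of radius $C\sqrt\tau$ about $\Phi(p)$. Therefore $F'\subset\Phi^{-1}(\Phi(p))$. Since $F$ is a connected component of this set, $F'=F$.
\end{proof}

\section{Uniqueness of the homotopy type of limits}

In this section, we identify the homotopy type of the limits and then prove Theorem \ref{criterion}. We start with a topological lemma.

\begin{lem}\label{sandwich}
Let $F$ be a compact analytic subset of a complex manifold. Let $U_t$ be a decreasing family of compact neighborhoods of $F$ with intersection $F$, such that all inclusions between them are homotopy equivalences. Then each inclusion $F\subset U_t$ is a homotopy equivalence.
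\end{lem}

\begin{proof}
The manifold has a triangulation in which $F$ is a subcomplex \cite{Lo}. So there is an open neighborhood $W\subset U_t$ of $F$ which deformation retracts to $F$. By compactness, there is $t'>t$ with
$$F\subset U_{t'}\subset W\subset U_t .$$
The inclusions $F\subset W$ and $U_{t'}\subset U_t$ are homotopy equivalences. Hence the middle inclusion has both a right and a left homotopy inverse, and is a homotopy equivalence. The other two are then homotopy equivalences as well.
\end{proof}

Combining this with Proposition \ref{nested}, we get the rigidity statement.

\begin{theo}\label{homotopy}
Let $\omega(t)$ be a type I solution of (\ref{flow}) satisfying (\ref{class}), $F$ a fibre and $p\in F$. Then every Cheeger-Gromov limit of $(X,\hat g(t),p)$ as $t\to T$ is diffeomorphic to one and the same open neighborhood of $F$ in $X$. The inclusion of $F$ in this neighborhood is a homotopy equivalence.
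\end{theo}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that the solution is of type I, and let $N$ be a limit based at a point of $F$. By Proposition \ref{limit}, $N$ is a shrinking soliton whose potential is proper and bounded below, with compact critical set. By Lemma \ref{frankel}, $b_k(N)$ is even for all odd $k$. By Theorem \ref{homotopy}, $b_k(F)=b_k(N)$. This contradicts the assumption on $F$.
\end{proof}

\section{Examples with cubic fibres}

In this section, we prove Theorems \ref{general-type} and \ref{threefold}. A line bundle, its restrictions and its first Chern class are denoted by the same letter. A hypersurface is \emph{one-nodal} if its only singularity is one ordinary double point. In the projective space of cubics, the one-nodal ones form a dense Zariski open subset of the discriminant hypersurface.

\begin{lem}\label{cubic}
A one-nodal cubic threefold has $b_3=9$, and a one-nodal cubic fivefold has $b_5=41$.
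\end{lem}

\begin{proof}
Let $F\subset\PP^{m+1}$ be a one-nodal cubic, $m=3$ or $5$. Place $F$ in a Lefschetz pencil, and let $F'$ be a nearby smooth member. Then $b_m(F')=(2^{m+2}-2)/3$, which is $10$ or $42$. Up to homotopy, $F$ is obtained from $F'$ by attaching an $(m+1)$-cell along a vanishing sphere $\delta$. Since $m$ is odd, the vanishing cycles of the pencil span $H_m(F',\mathbb Q)$, and they are conjugate up to sign under monodromy \cite[Chapters 2 and 3]{Vo}. Hence $[\delta]\ne0$ and $b_m(F)=b_m(F')-1$.
\end{proof}

\subsection{Divisorial and flipping contractions}\label{birational}
Let $(m,r)=(3,1)$ or $(5,2)$, and put $a=m-1-r>0$. Let $P$ be the quotient of $(\mathbb C^{m+2}\setminus0)\times(\mathbb C^{r+1}\setminus0)$ by the action
$$(\lambda,\mu)\cdot(x;\,w,y_1,\dots,y_r)=(\lambda x;\,\mu w,\lambda^{-1}\mu y_1,\dots,\lambda^{-1}\mu y_r)$$
of $(\mathbb C^*)^2$. It is a $\PP^r$-bundle over $\PP^{m+1}$. Let $H$ and $D$ be the line bundles of which $x_i$ and $w$ are sections. Then $y_j$ is a section of $D-H$, and
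$$K_P=-(m+2)H-D-r(D-H).$$
The sections $w$ and $x_iy_j$ of $D$ define a morphism $\phi_D$ from $P$ to a projective space. It contracts $Z=\{y=0\}\cong\PP^{m+1}$ to a point and is an embedding elsewhere. Together with the projection to $\PP^{m+1}$ it embeds $P$, so every positive combination of $H$ and $D$ is ample.

Fix a cubic form $q(x)$ defining a one-nodal hypersurface. Let $X\in|3H+(m+1)D|$ be given by
\begin{align}\label{equation}
w^{m+1}q(x)+\sum_{k=1}^{m+1}w^{m+1-k}G_k(x,y)=0,
\end{align}
where $G_k$ is a general form of degree $k+3$ in $x$ and degree $k$ in $y$. The base locus of these equations is the one-nodal cubic
$$F=X\cap Z=\{y=0,\ q=0\}.$$
By Bertini's theorem, $X$ is smooth outside $F$. At a smooth point of $F$ it is smooth because $dq\neq0$. At the node $x^0$ it is smooth because the linear form $G_1(x^0,\cdot)$ is not zero. Thus $X$ is a projective manifold of dimension $n=m+r$, which is $4$ or $7$.

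The map $\Phi=\phi_D|_X$ contracts $F$ and is an embedding elsewhere. In particular, $D^n>0$ on $X$. By adjunction,
\begin{align}\label{canonical}
K_X=a(D-H)+D.
\end{align}
Here $D-H$ is effective and $D$ is big, so $X$ is of general type. By the Lefschetz theorem, $b_1(X)=0$ and $H^2(X,\mathbb R)$ has basis $H,D$. Also $-K_X|_F=aH|_F$ is ample. So $\Phi$ contracts a $K_X$-negative extremal ray. The contraction is divisorial for $r=1$ and flipping for $r=2$.

\begin{proof}[Proof of Theorem \ref{general-type} (a), (b)]
Let $\omega_0$ be any K\"ahler metric on $X$, and write $[\omega_0]=2\pi(\alpha H+\beta D)$. Since $D|_F$ is trivial, $\alpha>0$. Put $T=\alpha/a$. By (\ref{canonical}),
$$[\omega_0]+2\pi TK_X=2\pi\gamma D$$
for some real $\gamma$. Intersecting with $D^{n-1}$, we get
$$\gamma D^n\ge T\,K_X\cdot D^{n-1}\ge TD^n>0.$$
So $\gamma>0$. The class $2\pi\gamma D$ is the pull-back by $\Phi$ of a K\"ahler class, and it is not K\"ahler. All other classes on the segment joining it to $[\omega_0]$ are K\"ahler. Thus $T$ is the singular time, and (\ref{class}) holds. Moreover,
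$$\lim_{t\to T}\int_X\omega(t)^n=(2\pi\gamma)^nD^n>0 .$$
By Lemma \ref{cubic} and Theorem \ref{criterion}, the singularity is of type II.

In higher dimensions we take $X\times B$, where $B$ is a projective manifold with ample canonical bundle. Since $b_1(X)=0$, every K\"ahler class on $X\times B$ is the sum of a K\"ahler class on $X$ and one on $B$. The latter stays K\"ahler when a positive multiple of $K_B$ is added. Hence every solution satisfies (\ref{class}) for the map $\Phi\times\mathrm{id}_B$, and is non-collapsing. This map has $F$ as a fibre, so Theorem \ref{criterion} applies again.
\end{proof}

\subsection{An example stable under deformations}
Let $P$ be as above with $(m,r)=(3,1)$, that is, the blow-up of $\PP^5$ at a point. Let $L$ be the pull-back of $\mathcal O_{\PP^1}(1)$ to $P\times\PP^1$, and $X$ a general member of the very ample system $|3H+4D+3L|$. Then $X$ is a smooth fivefold, and $H,D,L$ form a basis of $H^2(X,\mathbb R)$. The divisor $E=X\cap(Z\times\PP^1)$ has class $D-H$, and
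\begin{align}\label{canonical5}
K_X=-H+2D+L=E+D+L .
\end{align}

The divisor $E$ is a general hypersurface of bidegree $(3,3)$ in $\PP^4\times\PP^1$. It is smooth, and its fibres over $\PP^1$ trace out a general twisted cubic curve in the space of cubic threefolds. This curve meets the discriminant. It avoids the closed set of singular cubics which are not one-nodal, since that set has codimension at least two. So $E$, and every nearby hypersurface of the same bidegree, has a one-nodal fibre.

\begin{proof}[Proof of Theorem \ref{general-type} (c)]
Let $X'$ be a sufficiently small deformation of $X$, possibly $X$ itself. For $M=\mathcal O,H,D,L$, the higher cohomology of $M$ on $P\times\PP^1$ vanishes, and $\mathcal O(X)-M$ is ample. By the restriction sequence and Kodaira vanishing, $H^1(X,M)=H^2(X,M)=0$. Hence $H,D,L$ extend to $X'$ together with their sections. They remain globally generated, and $H+D+L$ remains ample. In particular, $D$ and $L$ define a morphism $\Phi:X'\to\PP^5\times\PP^1$.

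The normal bundle of $E$ in $X$ is $\mathcal O_E(-1,0)$. It has no cohomology, since $\mathcal O(-1,0)$ and $\mathcal O(-4,-3)$ have none on $\PP^4\times\PP^1$. By Kodaira's stability theorem \cite{Ko}, $E$ deforms to a smooth divisor $E'\subset X'$ of class $D-H$. The sections of $H$ and $L$ embed $E'$ in $\PP^4\times\PP^1$ as a hypersurface of bidegree $(3,3)$ close to $E$. The class $D$ vanishes on $E'$, so $\Phi$ contracts the fibres of $E'\to\PP^1$. Conversely, a curve $\Gamma$ contracted by $\Phi$ has $E'\cdot\Gamma=-H\cdot\Gamma<0$, and so lies in $E'$. Therefore $\Phi$ is generically finite, and one of its fibres is a one-nodal cubic threefold. By (\ref{canonical5}), $X'$ is of general type.

Let $[\omega_0]=2\pi(\alpha H+\beta D+\delta L)$ be a K\"ahler class on $X'$. Testing on a contracted curve gives $\alpha>0$. The equation of $E'$ has four cubic forms on $\PP^4$ as coefficients, and they have a common zero $x$. Testing on $\{x\}\times\PP^1\subset E'$ gives $\delta>0$. With $T=\alpha$,
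$$[\omega_0]+2\pi TK_{X'}=2\pi\big(\gamma D+(\delta+T)L\big)$$
for some $\gamma$. Intersecting with $D^3L$ and using (\ref{canonical5}), we get $\gamma D^4L\ge TD^4L>0$. As before, $T$ is the singular time, (\ref{class}) holds, and the limit volume is positive. Theorem \ref{criterion} completes the proof.
\end{proof}

\subsection{Threefolds fibred in cubic surfaces}
Here the Betti numbers alone give no obstruction, and we use Theorem \ref{homotopy} together with two further results.

First, by Sun and Zhang \cite[Theorem 3.1]{SZ}, a shrinking soliton $N$ admits a projective morphism onto an affine cone, with $-K_N$ relatively ample. The flow of $-\nabla f$ descends to the cone and contracts it to its vertex.

Second, let $S$ be a reduced irreducible projective Gorenstein surface with $-K_S$ ample and $K_S^2=3$. If $S$ is not normal, its normalization has $b_2\le2$ \cite[Theorem 1.1]{Re}. If $S$ is normal, it is either a cone over an elliptic curve, with $b_2=1$, or a cubic surface with rational double points \cite{HW}. In the last case $b_2(S)=7-\mu$, where $\mu$ is the sum of the Milnor numbers.

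\begin{proof}[Proof of Theorem \ref{threefold}]
Let $H$ and $L$ be the hyperplane classes of the two factors. They form a basis of $H^2(X,\mathbb R)$, and $K_X=-H$. Let $[\omega_0]=2\pi(\alpha H+\beta L)$ be K\"ahler. Curves in the fibres give $\alpha>0$. Three cubic forms on $\PP^3$ have a common zero, so $X$ contains a curve $\{x\}\times\PP^1$, and $\beta>0$. Thus $T=\alpha$ and the limit class is $2\pi\beta L$. As in the previous subsection, some fibre $F$ of $X\to\PP^1$ is a one-nodal cubic surface. It has
$$b_2(F)=6,\qquad H_4(F,\mathbb Z)=\mathbb Z[F],\qquad b_6(F)=0 .$$
The space $H^2(F,\mathbb Q)$ is the orthogonal complement of the $(-2)$-curve in the cohomology of the minimal resolution. So its cup product form is non-degenerate.

Suppose that the solution is of type I, and let $N$ be a limit based on $F$. We identify the homology and cohomology of $N$ with those of $F$ by Theorem \ref{homotopy} and (\ref{diffeo}). Since $b_6(N)=0$, $N$ is not compact.

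Let $N_0\subset N$ be the fibre over the vertex of the cone, and $\psi_s$ the flow of $-\nabla f_\infty$. The set $N_0$ is compact and invariant, so the maximum of $f_\infty$ on it is attained at a critical point of $f_\infty$. Hence $U_\infty$ is a neighborhood of $N_0$. The domains $\psi_s(U_\infty)$, $s\ge0$, decrease to $N_0$, and the inclusions between them are homotopy equivalences. By Lemma \ref{sandwich}, $N_0\subset N$ is a homotopy equivalence. Therefore $N_0$ has exactly one irreducible component $S$ of dimension two, and $[S]=\pm[F]$. The sign is positive, because $c_1(N)^2\cdot[S]>0$ and $c_1(X)^2\cdot[F]=3$.

The class $c_1(\mathcal O_N(S))$ is determined by $[S]$ through Poincar\'e duality. So it corresponds to $c_1(\mathcal O_X(F))|_F=0$. By adjunction, $S$ is a Gorenstein surface with $-K_S$ ample and $K_S^2=3$. The form $(\eta,\eta')\mapsto\eta\cdot\eta'\cdot[S]$ is non-degenerate on $H^2(N,\mathbb Q)$, so the normalization of $S$ has $b_2\ge6$. By the classification above, $S$ is a smooth or one-nodal cubic surface.

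In both cases the minimal resolution of $S$ is the blow-up of $\PP^2$ at six distinct points, no three on a line. Hence every one-parameter group of automorphisms of $S$ is trivial. The holomorphic flow $\psi_s$ preserves $S$, so $\nabla f_\infty$ vanishes on $S$. Since $f_\infty$ is not constant, $S$ is one of the critical manifolds $Z_j$ in Lemma \ref{frankel}. Thus $S$ is smooth, and $b_2(S)=7$. By (\ref{perfect}), some even Betti number of $N$ is at least $7$. But the even Betti numbers of $F$ are $1,6,1$. This contradiction proves the theorem.
\end{proof}

\subsection{Remarks on Theorems \ref{general-type} and \ref{threefold}}
Combined with the bound $R\le C/(T-t)$ of \cite{JS1}, these theorems produce Ricci-flat singularity models. Choose $(x_i,t_i)$ at which $(T-t)|\Rm|$ attains its maximum over $X\times[0,t_i]$, with these maxima tending to infinity, and rescale by $|\Rm|(x_i,t_i)$. A subsequence converges to a complete non-flat ancient solution with $R\equiv0$. By the evolution equation of $R$, it is Ricci-flat.

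We have not determined the tangent flows or the blow-up rate in our examples, and we do not treat non-collapsing singularities in dimension three. For the fourfold in Subsection \ref{birational}, the conjectural picture of \cite{SZ} and the K-stability of nodal cubic threefolds \cite{LX} suggest that the tangent flow lives on the total space of $\mathcal O_F(-1)$, which is singular along a line. This expectation plays no role in the proofs above.

\end{document}
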